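\documentclass[12pt]{article}

\usepackage{times,amssymb,amsthm,amsmath}

\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Eoo}{E_\infty}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Otop}{\mathcal{O}^{\mathrm{top}}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\BT}{\mathrm{BT}}
\newcommand{\Brhat}{\widehat{\mathrm{Br}}}
\newcommand{\syn}{\mathrm{syn}}
\newcommand{\ori}{\mathrm{or}}
\newcommand{\Lift}{\mathrm{Lift}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Or}{\mathrm{Or}}
\DeclareMathOperator{\Aut}{Aut}
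\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}

\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}

\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\begin{document}

\title{Brave new moduli\\ for K3 surfaces of every height}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
For every odd prime $p$ not dividing the degree, the structure sheaf of
the $p$-adic moduli stack of polarized K3 surfaces is refined to a sheaf
of even periodic $\Eoo$ ring spectra whose formal group is the formal
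Brauer group. The sheaf lives on the entire stack. This includes the
supersingular locus, where the formal Brauer group is additive and
neither Landweber's nor Lurie's theorem applies. The proof adds trivial
summands to the cohomology of the surfaces, which raises the codimension
of the supersingular locus, and then removes them by passing to the
fixed locus of an involution. As a consequence, the automorphism groups
of polarized K3 surfaces, tame or wild, act through $\Eoo$ maps.
\end{abstract}

\section*{Introduction}

The theorem of Goerss, Hopkins and Miller lifts the structure sheaf of
the moduli stack of elliptic curves to a sheaf of $\Eoo$ ring spectra,
see~\cite{Beh}. Lurie's theorem, see~\cite{EllII} and~\cite{Dav}, does
the same for stacks which are formally \'etale over a stack of
one-dimensional $p$-divisible groups. It is the source of topological
automorphic forms~\cite{BL}. K3 surfaces also carry one-dimensional
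formal groups, the formal Brauer groups of Artin and Mazur~\cite{AM},
whose heights run through $1,\dots,10$ and $\infty$. The basic question
about K3 cohomology is whether they obey a similar theorem.

Szymik~\cite{Szy10} realized the local rings of the moduli stack at
surfaces of finite height by ring spectra up to homotopy, and
Propp~\cite{Pro} gave explicit examples. In~\cite{Szy09}, Szymik used
crystals and obstruction theory to obtain $\Eoo$ structures on the
completed local rings at ordinary surfaces, together with actions of the
tame automorphism groups. The construction of a sheaf, on the ordinary
locus or further out, was left open there. The purpose of this paper is
to construct one on the whole stack.

\begin{maintheorem}
Let $p$ be an odd prime which does not divide $d$. Let $\cM$ be the
$p$-completion of the moduli stack of K3 surfaces with a primitive
polarization of degree $2d$, and let $\omega$ be its Hodge bundle. There
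is a sheaf $\Otop$ of $\Eoo$ ring spectra on the \'etale site of $\cM$
with the following property. If $\Spf A\to\cM$ is \'etale and classifies
$X$, then $E=\Otop(\Spf A)$ is even periodic, and there are natural
isomorphisms
\[
 \pi_{2j}E\cong H^0(\Spf A,\omega^{\otimes j}),
 \qquad
 \Spf E^0(\CP^\infty)\cong\Brhat_X .
\]
\end{maintheorem}

The main point is that the supersingular surfaces are included. Their
formal Brauer groups are additive, so there is no $p$-divisible group to
which Lurie's theorem could be applied. Landweber exactness fails as
well, since a noetherian local ring contains no infinite regular
sequence. We are not aware of an earlier $\Eoo$ structure on a K3
spectrum at a supersingular point of $\cM$.

The proof uses only the primitive cohomology $V$ of the surfaces,
regarded as a prismatic $F$-gauge, and it works for such objects of any
rank. This freedom is essential. There are three steps.

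First, near a point of finite height $h$, the formal Brauer group
defines an isotropic subobject $D\subset V$. Lurie's theorem accounts
for the deformations of $D^\perp$, the enlarged formal Brauer group.
There are $h-1$ further parameters, compare Nygaard and Ogus~\cite{NO}
and Yu~\cite{Yu}. These are governed by the exterior square of $D$,
which topology supplies through the calculation of Ravenel and
Wilson~\cite{RW}. The resulting rings are glued along the height
stratification, as is done for two heights in~\cite{Beh}.

Second, we replace $V$ by $V\oplus\cO^r$ and deform. The supersingular
locus of the enlarged base has codimension at least about $r/2$. The
glued ring therefore has the right homotopy groups in a range which
grows with $r$, even though it was built from finite heights alone.
Enlarging the lattice is a familiar device for orthogonal Shimura
varieties, see~\cite{MP}, where it serves other ends.

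Third, the original base is the fixed locus of the involution $(1,-1)$
of $V\oplus\cO^r$. At odd primes, such fixed loci are computed by
homotopy orbits in $\Eoo$ rings. Letting $r$ tend to infinity gives the
sheaf.

The result is $p$-adic. Nothing is claimed for primes dividing $2d$, nor
about uniqueness of the sheaf.

The text is arranged as follows. Sections~\ref{sec:gauges}
and~\ref{sec:flags} contain the algebraic geometry.
Section~\ref{sec:oriented} reviews oriented $p$-divisible groups and
constructs their exterior squares. Section~\ref{sec:lifts} carries out
the first step, and Section~\ref{sec:crossing} the other two.
Section~\ref{sec:symmetries} deals with automorphisms.

Throughout, $p$ is odd. Except in Section~\ref{sec:involutions}, rings,
tensor products and cotangent complexes are $p$-complete. Moduli stacks
are $p$-adic formal stacks defined on animated rings. Thus a ring map is
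\emph{formally \'etale} if its cotangent complex vanishes modulo $p$. A
\emph{cover} is a quasisyntomic cover. \emph{Even periodic} means that
the odd homotopy groups vanish, that $\pi_2$ is invertible over $\pi_0$,
and that $\pi_{2j}=\pi_2^{\otimes j}$ for all $j\in\ZZ$.

\section{K3 gauges}\label{sec:gauges}

This section describes the linear algebra which will stand in for K3
surfaces. The main references are~\cite{Bha}, \cite{GM}, and~\cite{MM}.

\subsection{Gauges and their moduli}

A \emph{gauge} over a ring $C$ is a vector bundle $M$ on the
syntomification $C^\syn$. Its cohomology $\RG(C,M)$ satisfies descent
for covers. Its de Rham realization is a vector bundle over $C$ with a
Hodge filtration $F^\bullet$, whose jumps are the \emph{weights} of $M$.
We normalize so that $\cO\{1\}$ has weight $-1$; this is opposite to the
sign in~\cite{GM}. If all weights are at least $-1$, we put
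$\Lie M=\gr^{-1}M$. Over a perfect ring, gauges embed fully faithfully
into $F$-crystals, and the weights are the Hodge slopes.

\begin{theorem}\label{thm:dieudonne}
{\upshape(\cite{GM}, Theorem A, and \cite{MM}, Theorems A and B)}
There is an exact covariant equivalence between gauges $D$ with weights
in $\{-1,0\}$ and $p$-divisible groups $G$. Under it, $\Lie D=\Lie G$
and
\[
 \RG(C,D/p^k)\simeq\RG_{\mathrm{fppf}}(C,G[p^k]).
\]
\end{theorem}

Gauges of weight $0$ will be called \emph{lattices}. They are the same
as lisse $\ZZ_p$-sheaves.

\begin{theorem}\label{thm:GM}
{\upshape(\cite{GM}, Theorems D and G)}
Let $\mathcal G$ be a smooth affine group scheme over $\ZZ_p$, and let
$\mu$ be a cocharacter whose weights on the Lie algebra are at most $1$.
The $\mathcal G$-torsors of type $\mu$ on $C^\syn\otimes\ZZ/p^k$ form a
smooth formal Artin stack with affine diagonal, and the transition maps
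in $k$ are smooth and surjective. Lifts along a square-zero extension
are classified by the lifts of the Hodge filtration.
\end{theorem}

We refer to $k$ as the \emph{level}. If no level is mentioned, the limit
over $k$ is meant. The deformation theory in~\cite{GM} also has a linear
form: if $M$ has weights at least $-1$ and $J\subset C$ has square zero,
then
\begin{equation}\label{eq:linear}
 \operatorname{cofib}\big(\RG(C,M)\to\RG(C/J,M)\big)\simeq\Lie M\otimes_CJ .
\end{equation}
Moreover, if $A$ is noetherian and $I$-adically complete, the points of
the above stacks over $A$ are the compatible systems of points over the
rings $A/I^m$, by~\cite{BHL}. We call this \emph{algebraization}.

\begin{definition}
A \emph{K3 gauge} of rank $n$ is a gauge $V$ with a perfect symmetric
form $V\otimes V\to\cO$ and weights $(-1,0,\dots,0,1)$. We write $\cX_n$
for the stack of these, and $\omega=F^1=(\Lie V)^{-1}$.

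A pair $(A,V)$ is \emph{versal} if $A$ is noetherian and $p$-torsion
free, $A/p$ is regular and $F$-finite, and the Kodaira--Spencer map
\[
 \Der(A/p)\longrightarrow\Hom(\omega,\gr^0V)/p
\]
is bijective. A morphism $(A,V)\to(A',V')$ is a ring map $f$ together
with an isometry $V'\cong f^*V$.
\end{definition}

By Theorem~\ref{thm:GM} for the orthogonal group, the tangent complex of
$\cX_n$ is $\Hom(\omega,\gr^0V)$. The cotangent complex of $A/p$ is the
finite projective module $\Omega^1_{A/p}$. Hence $\Spf A\to\cX_n$ is
formally \'etale for every versal pair.

\subsection{The formal group of a K3 gauge}\label{sec:formalgroup}

Let $M$ be a gauge with weights at least $-1$. If $p$ is nilpotent in
$C$ and $J$ is a nilpotent ideal, let $\Phi_M(C,J)$ be the cofibre of
$\RG(C,M)\to\RG(C/J,M)$. By~\eqref{eq:linear}, it is an iterated
extension of the modules $\Lie M\otimes J^i/J^{i+1}$. Thus $\Phi_M$ is a
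formal group with Lie algebra $\Lie M$. A map of gauges which is
bijective on $\Lie$ induces an isomorphism on $\Phi$. For the gauge of a
$p$-divisible group, $\Phi$ is the formal completion of that group.

Let $V$ be a K3 gauge over an algebraically closed field of
characteristic $p$. Suppose first that its crystal is not isoclinic.
Comparing Newton and Hodge polygons shows that the slopes are $-1/h$,
$0$, $1/h$ for some $h\leqslant n/2$, and that the break points lie on
the Hodge polygon. By~\cite{Kat}, 1.6.1, there is a decomposition
$V=D\oplus L\oplus D^\vee$ by slopes. Then $\Phi_V=\Phi_D$ has height
$h$.

If the crystal is isoclinic, then multiplication by some power of $p$ on
$V$ factors through a lattice. It therefore kills $\Phi_V$, and the
height is infinite. In this case $V$ is called \emph{supersingular}.

\subsection{Gauges associated with K3 surfaces}

The stack $\cM$ is a smooth formal Deligne--Mumford stack of relative
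dimension $19$, see~\cite{Riz}.

\begin{proposition}\label{prop:K3}
There is a K3 gauge $V$ of rank $21$ on $\cM$ which is versal on every
affine \'etale chart. Its line bundle $\omega$ is the Hodge bundle, and
$\Phi_V$ is the formal Brauer group.
\end{proposition}

\begin{proof}
Let $f\colon X\to\Spf A$ be the family over a chart. The complex
$\mathrm Rf^\syn_*\cO$ is perfect and commutes with base change, and its
realizations are the de Rham and crystalline cohomology of $X$,
see~\cite{GL} and~\cite{MM}. The Hodge cohomology of the fibres lies in
total degrees $0$, $2$ and $4$. By Nakayama's lemma, the complex is an
iterated extension of shifted gauges $H^0=\cO$, $H^2[-2]$ and $H^4[-4]$.

Let $\xi\colon\cO\to H^2\{1\}$ be the class of the polarization. As $2d$
is a unit, $\xi^2$ trivializes $H^4\{2\}$, and the cup product on
$H^2\{1\}$ is perfect. Both statements can be checked on Hodge
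cohomology. Put $V=\xi^\perp$, so that $H^2\{1\}=V\oplus\cO$. The
Kodaira--Spencer map is the classical one, which is bijective because
$p\nmid2d$.

By~\cite{APC}, 7.5.6, the cohomology of $\cO\{1\}$ on $X_C^\syn$ is the
$p$-completion of $\RG(X_C,\mathbb G_m)[-1]$. Apply this to $C$ and to
$C/J$, and take the cofibre. The result is $\RG(X_C,1+J\cO_X)$. The three
pieces $\cO\{1\}$, $(V\oplus\cO)[-2]$ and $\cO\{-1\}[-4]$ contribute
$1+J$, $\Phi_V(C,J)[-2]$ and $0$, respectively. Hence
$\Phi_V(C,J)=H^2(X_C,1+J\cO_X)$, which is the functor of Artin and
Mazur.
\end{proof}

\subsection{The supersingular locus}

The following estimate and its proof go back to Ogus~\cite{Ogu01}. We
need it in arbitrary rank.

\begin{proposition}\label{prop:codim}
If $(A,V)$ is versal of rank $n$, the supersingular locus has
codimension at least $n/2-1$ in $\Spec A/p$.
\end{proposition}

\begin{proof}
Let $\kappa$ be the residue field at a generic point of that locus. As
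$\Omega^1_{A/p}$ has rank $n-2$, this point has codimension
$n-2-\dim_\kappa\Der(\kappa)$.

The de Rham realization over $\kappa$ has a connection, the Hodge
filtration $F^1\subset F^0$, and a horizontal conjugate filtration
$C_{-1}\subset C_0$. The Cartier isomorphism from the Frobenius pullback
of $F^0/F^1$ to $C_0/C_{-1}$ is horizontal. If $(M,\varphi)$ is the
crystal over $\bar\kappa$, then inside $M/pM$ we have
\begin{align*}
 F^1&=p(M+\varphi^{-1}M)/pM, & F^0&=(M\cap\varphi^{-1}M)/pM,\\
 C_{-1}&=p(M+\varphi M)/pM, & C_0&=(M\cap\varphi M)/pM,
\end{align*}
and the Cartier isomorphism is induced by $\varphi$.

A supersingular K3 crystal $M$ is contained in a $\varphi$-stable
lattice $M'$ with $pM'\subset(M')^\vee$, see~\cite{Ogu79}, Section~3,
or~\cite{HP}, Section~5.2. Put $M_j=M+\varphi M+\dots+\varphi^jM$. Then
the $W_j=pM_j/pM$ form an increasing chain of isotropic subspaces of
$F^0$. We have $W_1=C_{-1}$, and $W_{j+1}/C_{-1}$ is the image of $W_j$
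under the Cartier map. By induction, each $W_j$ is defined over $\kappa$
and horizontal.

The union of the $M_j$ is a lattice stable under the isometry $\varphi$,
hence under $\varphi^{-1}$. So the union $W$ of the $W_j$ contains
$F^1$. The Kodaira--Spencer map therefore embeds $\Der(\kappa)$ into
$\Hom(F^1,W/F^1)$, which has dimension at most $n/2-1$.
\end{proof}

\subsection{Adding trivial summands}

Give $\cO^r$ the form which is the sum of $r$ squares.

\begin{proposition}\label{prop:thickening}
Let $(A,V)$ be versal with $\omega$ free. There are versal pairs
$(A_r,V_r)$ with involutions $\sigma$, functorial in $(A,V)$, with the
following properties.
\begin{enumerate}
\item[(i)] We have $A_r\cong A[[t_1,\dots,t_r]]$ with $\sigma t_i=-t_i$.
Modulo the ideal $(t)$, the gauge $V_r$ is $V\oplus\cO^r$, and $\sigma$
acts trivially on $A$ and as $(1,-1)$ on $V\oplus\cO^r$.
\item[(ii)] There are natural equivariant surjections $A_{r+1}\to A_r$
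over $A$, along which $V_{r+1}$ pulls back to $V_r\oplus\cO$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $e$ generate $\omega$, and let $\varepsilon_1,\dots,\varepsilon_r$ be
the basis of $\cO^r$. Over $A[t]/(t)^2$, the line spanned by
$e+\sum t_i\varepsilon_i$ is isotropic. By Theorem~\ref{thm:GM}, it
defines a deformation of $V\oplus\cO^r$. By smoothness and
algebraization, this extends to a K3 gauge $V_r$ over $A_r=A[[t]]$. Its
Kodaira--Spencer map is bijective modulo $(t)$, hence bijective.

Formal \'etaleness now gives a universal property. Let $J\subset C$ be a
nilpotent ideal containing $p$. Then maps $A_r\to C$ which take $(t)$
into $J$ correspond to maps $A\to C/J$ together with a lift of
$V\oplus\cO^r$ to a K3 gauge over $C$.

This property and algebraization give the functoriality. They also give
the involution, from the automorphism $(1,-1)$ of $V\oplus\cO^r$, and
the maps in~(ii), from the deformation $V_r\oplus\cO$. The involution
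acts by $-1$ on $(t)/(t)^2$, so we may replace $t_i$ by
$(t_i-\sigma t_i)/2$.
\end{proof}

\section{Flagged K3 gauges}\label{sec:flags}

We now describe the structure which a K3 gauge acquires near the strata
of finite height.

\subsection{Admissible subgauges}

A subbundle $D$ of a K3 gauge $V$ is \emph{admissible} if it is
isotropic with weights $(-1,0,\dots,0)$. It is then the gauge of a
one-dimensional $p$-divisible group, $\Phi_D=\Phi_V$, and $D^\perp/D$ is
a lattice. Let $\cP=\cP_{n,h}$ be the stack of K3 gauges of rank $n$
with an admissible subgauge of rank $h$.

Theorem~\ref{thm:GM} applies to $\cP$, using the stabilizer of an
isotropic summand in the orthogonal group. The only condition which $D$
imposes on the Hodge line is that it is not orthogonal to $D$ at any
point, and this is an open condition. Therefore $\cP\to\cX_n$ is \'etale
at each level, and formally \'etale in the limit.

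\begin{proposition}\label{prop:subgauge}
Let $A$ be noetherian and complete for an ideal $I$ which contains $p$.
Let $V$ be a K3 gauge over $A$ of height $h<\infty$ at all points of
$\Spec A/I$. Then $V$ has a unique admissible subgauge of rank $h$, and
this is contained in every admissible subgauge.
\end{proposition}

\begin{proof}
By algebraization and the topological invariance of \'etale stacks,
applied at each level, admissible subgauges over $A$ correspond
bijectively to those over the perfection of $A/I$. Over that ring, the
Newton--Hodge decomposition (\cite{Kat}, 2.4.2 and 2.5.1) splits off the
part of slope $-1/h$, which is admissible. Any admissible subgauge of
rank $h$ has a formal group of height $h$. So it is isoclinic of slope
$-1/h$ and equals that summand.

The $p$-divisible group of an arbitrary admissible subgauge has a
connected--\'etale sequence over $A$, because its formal height is
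constant modulo $I$. The connected part gives an admissible subgauge of
rank $h$.
\end{proof}

A \emph{flag} of type $S$, for a finite non-empty set $S$ of positive
integers, is a nested family $(D_j)_{j\in S}$ of admissible subgauges in
which $D_j$ has rank $j$.

\subsection{The fracture cube}\label{sec:cube}

Let $(A,V)$ be versal of rank $n$ with $\omega$ free. A coordinate on
$\Phi_V$ gives the usual ideals $I_h=(p,v_1,\dots,v_{h-1})$. Let $\sL_h$
be the operation which inverts $v_h$ and then completes at $I_h$. On
$A$-algebras, this is completion along the locus of height exactly $h$,
so it does not depend on the coordinate. For $S=\{h_0<\dots<h_l\}$, put
\[
 A_S=\sL_{h_0}\cdots\sL_{h_l}A .
\]
These rings form a diagram on the poset of all $S$. They vanish unless
$S\subset\{1,\dots,H\}$, where $H=\lfloor n/2\rfloor$.

Localization and completion preserve regularity and $F$-finiteness, and
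they commute with $\Omega^1$ for $F$-finite noetherian rings. Hence each
$(A_S,V)$ is versal. Proposition~\ref{prop:subgauge} provides $D_h$ over
$A_{\{h\}}$, and shows that $D_i\subset D_j$ over $A_{\{i,j\}}$ for
$i<j$. Thus $V$ has a canonical flag of type $S$ over $A_S$.

\begin{proposition}\label{prop:cube}
Let $c$ be an integer with $2\leqslant c\leqslant n/2-1$. Then
$\lim_SA_S=A$, and $\lim^s_SA_S=0$ for $0<s<c-1$.
\end{proposition}

\begin{proof}
Write $1-\sL_h$ for the fibre of the map from the identity to $\sL_h$.
The fibre of $A\to\mathrm R\!\lim_SA_S$ is
\[
 Z=(1-\sL_1)\cdots(1-\sL_H)A .
\]
Local cohomology at $I_h$ does not see the completion at $I_h$.
Therefore $\RG_{I_h}(1-\sL_h)M\simeq\RG_{I_{h+1}}M$ for every $M$, and
inductively $Z/p\simeq\RG_{I_{H+1}}(A/p)$. The ideal $I_{H+1}$ cuts out
the supersingular locus in the regular ring $A/p$. By
Proposition~\ref{prop:codim}, the complex $Z/p$ lies in cohomological
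degrees at least $c$. As $Z$ is $p$-complete, so does $Z$.
\end{proof}

\subsection{Surgery data}\label{sec:surgery}

We now encode a flagged K3 gauge by means of $p$-divisible groups and
lattices only. This is a case of Ranicki's algebraic surgery~\cite{Ran}.
Since $2$ is invertible, $\Sym^2$ and $\Lambda^2$ of a complex are
summands of its tensor square, and $\Sym^2(D[1])=\Lambda^2D[2]$.

Given a flag of type $S$, let $T_S$ be the poset of pairs $i\leqslant j$
in $S$, where $(i,j)\leqslant(i',j')$ if $i'\leqslant i$ and
$j\leqslant j'$. The lattices
\[
 N_{ij}=D_i^\perp/D_j
\]
form a diagram on $T_S$. The boundary maps $V/D_j\to D_j[1]$ restrict to
a natural transformation
\[
 x\colon N_{ij}\longrightarrow D_j[1].
\]
Let $c_V$ be the section of $\Sym^2V$ which is inverse to the form. Its
image in $\Sym^2(V/D_j)$ lies in $\Sym^2N_{ij}$, and this defines a
compatible family $c$ of sections. The composite $V\to V/D_j\to D_j[1]$
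is canonically null. Therefore $\Sym^2(x)(c)$ has a canonical
null-homotopy $\nu$ in $\Lambda^2D_j[2]$, natural in $(i,j)$. All of this
is natural for maps of gauges which preserve $c_V$ and the flag.

If $S=\{h\}$, there is only one lattice $L=D^\perp/D$, and $c$ is the
inverse of its form.

\begin{proposition}\label{prop:surgery}
This construction identifies $\cP_{n,h}$ with the stack of quadruples
$(D,L,x,\nu)$. Here $D$ is the gauge of a one-dimensional $p$-divisible
group of height $h$, $L$ is a lattice of rank $n-2h$ with a perfect
symmetric form, $x\colon L\to D[1]$ is a map, and $\nu$ is a
null-homotopy of $\Sym^2(x)(c)$.
\end{proposition}

\begin{proof}
The conditions on the weights correspond. So it suffices to prove the
analogous statement for vector bundles on any derived stack on which $2$
is invertible, and this is a local question.

Fix $D$ and $L$ over an affine base. Both spaces are then connected. The
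loop group of each is an extension of $\Hom(L,D)$ by $\Lambda^2D$, and
the map between the quotients is the identity up to sign. To compute the
map between the subgroups we may take $L=0$. Then $\nu$ amounts to a
$\Lambda^2D$-torsor.

Choose a basis $(e_i)$ of $D$ and an isotropic complement with dual
basis $(f_i)$. The symmetric square of the cone of $V\to V/D$ is the
complex
\[
 \Lambda^2V\longrightarrow V\otimes V/D\longrightarrow\Sym^2(V/D).
\]
Up to a power of $2$, the null-homotopy $\nu$ is the cycle
$\sum e_i\otimes\bar f_i$. The torsor consists of its preimages in
$\Lambda^2V$, and $\sum e_i\wedge f_i$ is one of them. The automorphism
$f_i\mapsto f_i+\sum_ja_{ij}e_j$, with $(a_{ij})$ alternating, translates
it by $2\sum_{i<j}a_{ij}e_i\wedge e_j$. So the map on $\Lambda^2D$ is
multiplication by a unit.
\end{proof}

\section{Oriented $p$-divisible groups}\label{sec:oriented}

This section provides the topological counterparts of $D$ and
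$\Lambda^2D$.

\subsection{Test rings and Lurie's theorem}

Let $\cE$ be the $\infty$-category of even periodic $\Eoo$ rings $B$ for
which $\pi_0B$ is $p$-complete and $p$-torsion free. A map is a
\emph{cover} if it is one on $\pi_0$. This defines a topology on
$\cE^{\mathrm{op}}$; we pass to a larger universe to form sheaves. By
flat descent, the functor $\cO\colon B\mapsto B$ is a sheaf, as are its
homotopy groups, and finite projective modules descend. We write
$\Spec B$ for the functor represented by $B$. For a stack $\cY$ as in
the previous sections, we put $\cY^\flat(B)=\cY(\pi_0B)$.

\begin{lemma}\label{lem:lifting}
Let $B\in\cE$, and let $\pi_0B\to C$ be formally \'etale, with $C$
$p$-torsion free. Then the functor
$B'\mapsto\Hom_{\pi_0B}(C,\pi_0B')$ on $B$-algebras in $\cE$ is
represented by an object of $\cE$ with $\pi_0=C$.
\end{lemma}

\begin{proof}
The $\Eoo$ cotangent complex of $\pi_0B\to C$ vanishes modulo $p$,
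because the algebraic one does (\cite{SAG}, Section~25.3). The Postnikov
tower of $b=\tau_{\geqslant0}B$ consists of square-zero extensions by
$p$-complete modules. By~\cite{HA}, Section~7.4, the algebra $C$ lifts
uniquely through this tower, to a $p$-complete connective $b$-algebra
$c$ with $c\otimes_b\pi_0B\simeq C$. For the same reason, maps from $c$
to a $p$-complete connective $b$-algebra are determined by, and can be
prescribed on, $\pi_0$. As the homotopy groups of $b$ are projective
over $\pi_0B$, we have $\pi_*c=C\otimes\pi_*b$. Take $c\otimes_bB$.
\end{proof}

A $p$-divisible group $\bG$ over $B$ is one over $\tau_{\geqslant0}B$, in
the sense of~\cite{EllII}. It has an underlying group $G$ over $\pi_0B$.
An \emph{orientation} identifies its identity component with the Quillen
formal group $\Spf B^{\CP^\infty}$. Let $\BT_h^\ori(B)$ be the space of
oriented groups of height $h$, and let $\BT_h$ be the stack of
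one-dimensional $p$-divisible groups of height $h$.

Let $R=\ZZ_p[[u_1,\dots,u_{h-1}]]$ be the Lubin--Tate ring of the Honda
group of height $h$. We give it the $p$-adic topology. The map
$\Spf R\to\BT_h$ is formally \'etale, because $R/p$ is regular and
$F$-finite and the Kodaira--Spencer map is bijective. Lurie's results,
applied to the group over $R/p$, therefore take the following form.

\begin{theorem}\label{thm:lurie}
{\upshape(\cite{EllII}, 3.4.1 and 6.0.3; see also~\cite{Dav})}
There is an $E_h\in\cE$ with $\pi_0E_h=R$ and
\[
 \Spec E_h\simeq(\Spf R)^\flat\times_{\BT_h^\flat}\BT_h^\ori .
\]
\end{theorem}

\begin{lemma}\label{lem:cover}
The map $\Spf R\to\BT_h$ is representable by covers. For any
$\Spec B\to\BT_h^\ori$, the pullback of $\Spec E_h$ is represented by a
cover $B\to B'$, and $\Spf\pi_0B'=\Spf R\times_{\BT_h}\Spf\pi_0B$.
\end{lemma}

\begin{proof}
At each level, $\Spf R$ is noetherian and formally smooth over a smooth
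Artin stack with affine diagonal. So the map is affine and flat, and
this persists in the limit. It is surjective, since a one-dimensional
$p$-divisible group of height $h$ over an algebraically closed field is
determined by its formal height, and all of $1,\dots,h$ occur over
$R/p$. Its cotangent complex vanishes. The second statement now follows
from Theorem~\ref{thm:lurie} and Lemma~\ref{lem:lifting}.
\end{proof}

Let $\cD(B)$ be the symmetric monoidal $\infty$-category of $p$-complete
sheaves of $\ZZ$-modules on the site of $B$-algebras in $\cE$. Lattices
over $\pi_0B$ are objects of it. For a $p$-divisible group $\bG$, let
$T\bG\in\cD(B)$ be the completion of $\bG[-1]$, so that
$T\bG/p^k=\bG[p^k]$. This functor is fully faithful. Its image is closed
under extensions, because torsors under finite flat groups are finite
flat.

A gauge $M$ over $\pi_0B$ defines an object $M^\flat$ of $\cD(B)$ by
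$M^\flat(B')=\RG(\pi_0B',M)$, and this construction is lax symmetric
monoidal. If $D$ is the gauge of $G$, then Theorem~\ref{thm:dieudonne}
shows that $(D/p^k)^\flat$ is coconnective, and it gives a natural map
$T\bG\to D^\flat$.

\subsection{Exterior squares}

Let $\bG$ be oriented of height $h$ over $B\in\cE$. As $G$ is
one-dimensional, $\Lambda^2D$ has weights in $\{-1,0\}$. It is therefore
the gauge of a $p$-divisible group $\Lambda^2G$, and the cup product
gives pairings $G[p^k]\times G[p^k]\to(\Lambda^2G)[p^k]$. Consider the
sheaf of spaces
\[
 \cN_k=\Omega^\infty(\Lambda^2T\bG/p^k).
\]
The next result is a variant of the description of exterior powers by
Eilenberg--Mac Lane spaces, which is due to Ravenel and Wilson~\cite{RW}
and was developed in~\cite{BuL}, \cite{Pet}, \cite{HL},
and~\cite{EllIII}. We give a proof in the form that we need.

\begin{proposition}\label{prop:exterior}
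The $B$-algebra $\cO(\cN_k)$ is finite projective, compatibly with base
change and with finite powers of $\cN_k$. Thus $H_k=\Spec\cO(\cN_k)$ is
a sheaf of connective $\ZZ$-modules, which receives a map from
$\Lambda^2T\bG/p^k$ and is functorial in $\bG$ and $k$. There is a unique
isomorphism between its underlying group scheme over $\pi_0B$ and
$(\Lambda^2G)[p^k]$ which respects the pairings, and it is natural.
\end{proposition}

\begin{proof}
\emph{Step 1.} On connective $\ZZ/p^k$-modules, $\Omega^\infty\Lambda^2$
preserves sifted colimits. So it is left Kan extended from the finite
free modules $P$. Hence $\cN_k$ is the colimit of the finite flat schemes
$\Hom(P,\bG[p^k])$, indexed by the pairs $(P,\xi\in\Lambda^2P)$. Let $Q$
be the $p$-completed colimit of the $B$-linear duals of their rings of
functions. It commutes with base change, and $\cO(\cN_k^a)$ is dual to
$Q^{\otimes a}$. We have to show that $Q$ is finite projective. By
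Lemma~\ref{lem:cover}, we may assume $B=E_h$.

\emph{Step 2.} Let $1\leqslant t\leqslant h$. There is a finite flat cover
$B_t$ of $L_{K(t)}E_h$ over which $\bG[p^k]$ is the sum of its connected
part and $(\ZZ/p^k)^{h-t}$; for $t=h$ take $E_h$ itself. The orientation
identifies the connected part with the spectrum of $B_t^{B\ZZ/p^k}$, see
\cite{EllII}, Section~4.6. So there is a map of sheaves of modules
\[
 \Lambda_t=\ZZ/p^k[1]\oplus(\ZZ/p^k)^{h-t}\longrightarrow\bG[p^k],
\]
with constant source, which induces an equivalence on the functions on
all finite powers. Consequently $L_{K(t)}(Q\otimes B_t)$ is the completed
$B_t$-homology of the space
\[
 \Omega^\infty\Lambda^2\Lambda_t
 =K(\ZZ/p^k,2)\times K(\ZZ/p^k,1)^{h-t}\times(\ZZ/p^k)^{\binom{h-t}2}.
\]
By~\cite{RW}, the $K(t)$-homology of $K(\ZZ/p^k,q)$ is even of dimension
$p^{k\binom tq}$. Since $\binom t2+t(h-t)+\binom{h-t}2=\binom h2$, the
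module $L_{K(t)}(Q\otimes B_t)$ is free of rank $\rho=p^{k\binom h2}$ for
every $t$.

\emph{Step 3.} In particular, $Q'=L_{K(h)}Q$ is free of rank $\rho$.
Consider the maps
\[
 w_a\colon\bG[p^k]^{2a}\longrightarrow\cN_k,
 \qquad (y_i,z_i)\longmapsto\textstyle\sum_iy_i\wedge z_i .
\]
By~\cite{RW}, the algebra $K(h)_*K(\ZZ/p^k,2)$ is generated by the
circle products of classes from $K(\ZZ/p^k,1)$. By Nakayama's lemma,
the dual of $\cO(\bG[p^k]^{2a})$ therefore surjects onto $\pi_0Q'$ for
large $a$. Hence $\pi_0Q\to\pi_0Q'$ is surjective.

It follows that $L_{K(t)}(Q\otimes B_t)\to Q'\otimes B_t$ is a surjection
between free modules of the same rank, and so an equivalence. Thus the
fibre of $Q\to Q'$ is $K(t)$-acyclic for $1\leqslant t\leqslant h$. By
descending induction, it vanishes modulo $(p,u_1,\dots,u_{t-1})$ for all
these $t$. For $t=1$, this says that $Q\simeq Q'$. We have also seen that
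$w_a^*$ is split injective on $\pi_0\cO(\cN_k)$ for large $a$.

\emph{Step 4.} Over $R$, the group schemes underlying the $H_k$ form a
$p$-divisible group. Indeed, they are finite flat, and their closed
fibres come from the spaces $K(\ZZ/p^k,2)$, which form a $p$-divisible
group by~\cite{RW} and~\cite{BuL}.

Over the fraction field of $R$, the pairing maps the exterior square of
the \'etale group $G[p^k]$ onto $H_k$, because $w_a^*$ is injective. The
orders agree, so this map is an isomorphism. The pairing also identifies
the generic fibre of $\Lambda^2G$ with the exterior square, because the
\'etale realization of gauges is a tensor functor. By Tate's
theorem~\cite{Tat}, a homomorphism between the generic fibres of
$p$-divisible groups over the normal domain $R$ extends uniquely. This
gives the isomorphism over $R$.

The split injectivity of $w_a^*$ shows that an isomorphism which
respects the pairings is unique over any base, and natural. In
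particular, it descends along covers.
\end{proof}

We put
\[
 F(\bG)=\lim_k\Omega^\infty\RG(B,H_k[2]).
\]
The proposition gives natural pointed maps
\begin{equation}\label{eq:F}
 \Omega^\infty\RG\big(B,\Sym^2(T\bG[1])\big)\longrightarrow F(\bG)
 \longrightarrow\Omega^\infty\RG(\pi_0B,\Lambda^2D[2]).
\end{equation}
Their composite is the map induced by $T\bG\to D^\flat$ and the cup
product. To see this, note that both come from maps
$\Lambda^2T\bG/p^k\to(\Lambda^2D/p^k)^\flat$ which agree on the sections
$y\wedge z$. The source is connective and the target is coconnective, so
the space of homotopies between them is contractible. In particular, the
identification is coherently natural.

\section{$\Eoo$ structures in the presence of a flag}\label{sec:lifts}

In this section, an $\Eoo$ ring is attached to every versal pair with a
flag. It is the ring of functions on the space of oriented lifts of the
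surgery data.

\subsection{Oriented lifts}

Let $\cJ$ be the category of triples $(A,V,D_\bullet)$, where $(A,V)$ is
versal of any rank and $D_\bullet$ is a flag of any type $S$. Morphisms
to a triple $(A',V',D'_\bullet)$ of type $S'$ exist only if
$S\subset S'$. Such a morphism consists of a ring map $f\colon A\to A'$
and an isometric embedding $V'\to f^*V$ whose orthogonal complement is a
lattice, and which identifies $D'_j$ with $f^*D_j$ for all $j\in S$.

Fix an object of $\cJ$. It has a diagram of lattices $N_{ij}$ with
sections $c$, as in Section~\ref{sec:surgery}. For an $A$-algebra $C$,
let $\Cl(C)$ be the space of the following data:
\begin{itemize}
\item a diagram $(M_j)_{j\in S}$ of gauges of one-dimensional
$p$-divisible groups over $C$;
\item a natural transformation $x\colon N_{ij}\to M_j[1]$ on $T_S$;
\item a null-homotopy of the image of $c$ in
$\lim_{T_S}\Omega^\infty\RG(C,\Lambda^2M_j[2])$.
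\end{itemize}
Section~\ref{sec:surgery} provides a tautological point of $\Cl(C)$, with
$M_j=D_j$.

For $B\in\cE$ with a map $A\to\pi_0B$, let $\Or(B)$ be the space of the
following data:
\begin{itemize}
\item a diagram $(\bG_j)_{j\in S}$ of oriented $p$-divisible groups over
$B$;
\item a natural transformation $x\colon N_{ij}\to T\bG_j[1]$ on $T_S$;
\item a null-homotopy of the image of $c$ in $\lim_{T_S}F(\bG_j)$.
\end{itemize}
The maps $T\bG\to D^\flat$ and~\eqref{eq:F} define a map
$\Or(B)\to\Cl(\pi_0B)$.

\begin{definition}
Let $\Lift(A,V,D_\bullet)$ be the functor on $\cE$ whose value at $B$ is
the space of maps $A\to\pi_0B$ together with a point in the fibre of
$\Or(B)\to\Cl(\pi_0B)$ over the tautological point. Put
\[
 E(A,V,D_\bullet)=\Gamma\big(\Lift(A,V,D_\bullet),\cO\big).
\]
\end{definition}

This is a functor from $\cJ$ to $\Eoo$ rings. Indeed, for a morphism in
$\cJ$, the orthogonal projection $f^*V\to V'$ preserves the flags and
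carries $c_V$ to $c_{V'}$. It induces a map of diagrams
$f^*N_{ij}\to N'_{ij}$ on $T_S$ which preserves $c$. Both $\Cl$ and $\Or$
are contravariant in the diagram $(N,c)$, by restriction and
precomposition. These operations preserve the tautological points, by
the naturality noted in Section~\ref{sec:surgery}.

\begin{lemma}\label{lem:reduction}
If $m=\min S$, then $\Lift(A,V,D_\bullet)\to\Lift(A,V,D_m)$ is an
equivalence.
\end{lemma}

\begin{proof}
The inclusion of the row $\{(m,j)\}$ into $T_S$ has the left adjoint
$(i,j)\mapsto(m,j)$. So a diagram which depends only on $j$ is right Kan
extended from this row. Hence $x$ is the same as its restriction to the
row. The null-homotopy is the same as its restriction to the initial
object $(m,m)$ of the row. It remains to consider the squares
\[
 \begin{array}{ccc}
  N_{mm}&\longrightarrow&N_{mj}\\
  \downarrow&&\downarrow\\
  T\bG_m[1]&\longrightarrow&T\bG_j[1]
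 \end{array}
\]
and their classical analogues. Call a point of $\Or$ or $\Cl$
\emph{good} if all of them are pushouts. The good points form unions of
components. The tautological point is good, since the kernel of
$N_{mm}\to N_{mj}$ is $D_j/D_m$.

The vertical fibres are of the form $T\mathbf P$ for $p$-divisible groups
$\mathbf P$. A map between such groups is an equivalence if it is one on
underlying groups. So a point of $\Or$ which lies over a good point is
good.

Conversely, given $\bG_m$ and $N_{mm}\to T\bG_m[1]$, the pushout comes
from an extension of the \'etale group $(D_j/D_m)\otimes\QQ_p/\ZZ_p$ by
$\bG_m$. This has the same identity component as $\bG_m$, so it inherits
the orientation. Thus restriction to $m$ is an equivalence on the good
points of $\Or$. The same holds for $\Cl$, and the claim follows by
taking fibres.
\end{proof}

\subsection{A calculation of the homotopy groups}

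\begin{theorem}\label{thm:flagged}
The $\Eoo$ ring $E=E(A,V,D_\bullet)$ is even periodic. There are
isomorphisms $\pi_{2j}E\cong\omega^{\otimes j}$ and
$\Spf E^0(\CP^\infty)\cong\Phi_V$, natural on $\cJ$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:reduction}, we may compute with $S=\{h\}$. Let
$\cP^\ori(B)$ be the space of quadruples $(\bG,L,x,\nu)$, where $\bG$ is
oriented of height $h$, $L$ is a lattice of rank $n-2h$ with a perfect
symmetric form, $x\colon L\to T\bG[1]$ is a map, and $\nu$ is a
null-homotopy of the image of $c$ in $F(\bG)$. By
Proposition~\ref{prop:surgery}, there is a map $\cP^\ori\to\cP^\flat$,
and
\[
 \Lift=(\Spf A)^\flat\times_{\cP^\flat}\cP^\ori .
\]

Let $E^0$ be a product of copies of $E_h$, one for each isometry class
of unimodular quadratic $\ZZ_p$-modules $L_0$ of rank $n-2h$. There are
at most two. Put $R^0=\pi_0E^0$. The quadruples $(\bG,L_0,0,0)$ define a
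map $\Spec E^0\to\cP^\ori$, which lies over a map $\Spf R^0\to\cP$. We
claim that both maps are representable by covers, compatibly with
passage to $\pi_0$.

Given a point of $\cP^\ori(B)$, the fibre product is obtained in four
stages.
\begin{enumerate}
\item Identify $\bG$ with a pullback of the group over $E_h$. This is a
cover by Lemma~\ref{lem:cover}.
\item Choose an isometry of $L$ with some $L_0$. This is a pro-finite
\'etale cover.
\item Choose a null-homotopy of $x$. This is an inverse limit of torsors
under the finite flat groups $\Hom(L,\bG[p^k])$.
\item Now $\nu$ is a loop in $F(\bG)$, and we choose a null-homotopy of
it. This is an inverse limit of torsors under the finite flat groups
$H_k$.
\end{enumerate}
By Theorem~\ref{thm:dieudonne}, the classical fibre product is obtained
in the same four stages, with the groups $\Hom(L,G[p^k])$ and
$(\Lambda^2G)[p^k]$. These underlie the groups above, by
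Proposition~\ref{prop:exterior}. An equivariant map of torsors is an
isomorphism, so the claim follows.

Hence the \v Cech nerve of $\Spec E^0\to\cP^\ori$ is $\Spec E^\bullet$
for a cosimplicial object $E^\bullet$ of $\cE$. The rings
$R^\bullet=\pi_0E^\bullet$ form the \v Cech nerve of $\Spf R^0\to\cP$.
Define $A^\bullet$ by $\Spf A^\bullet=\Spf A\times_\cP\Spf R^\bullet$.
This is the \v Cech nerve of a cover $A\to A^0$.

The maps $\Spf A\to\cX_n$ and $\cP\to\cX_n$ are formally \'etale. So the
same holds for $\Spf A\to\cP$, and for its base changes $R^l\to A^l$. By
Lemma~\ref{lem:lifting}, the functor
\[
 \Lift\times_{\cP^\ori}\Spec E^l
 \simeq(\Spf A^l)^\flat\times_{(\Spf R^l)^\flat}\Spec E^l
\]
is represented by some $B^l\in\cE$ with $\pi_0B^l=A^l$. As $\cO$ is a
sheaf, $E\simeq\operatorname{Tot}B^\bullet$.

At every point of $\Lift$ with values in a ring $B$, the orientation
identifies the formal group of $B$ with the pullback of
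$\Phi_{D_j}=\Phi_V$, independently of $j$. In particular,
$\pi_{2j}B^\bullet=\omega^{\otimes j}\otimes_AA^\bullet$. By flat descent,
the spectral sequence for the totalization collapses and gives the
stated homotopy groups. The isomorphisms of formal groups descend as
well. All these isomorphisms are characterized by their effect at the
points of $\Lift$, so they are natural on $\cJ$.
\end{proof}

\section{Crossing the supersingular locus}\label{sec:crossing}

Flags do not exist at supersingular points. This section shows how to do
without them.

\subsection{Fixed loci of involutions}\label{sec:involutions}

If the group $C_2$ acts on an $\Eoo$ ring $e$, we write $e_{hC_2}$ for
the colimit of the action \emph{in the $\infty$-category of $\Eoo$
rings}. Nothing is completed in this subsection.

\begin{proposition}\label{prop:fixed}
Let $e$ be a connective $\Eoo$ ring with even homotopy groups, in which
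$2$ is invertible, and let $C_2=\langle\sigma\rangle$ act on it. Let
$t_1,\dots,t_r$ be elements of the Jacobson radical of $\pi_0e$ with
$\sigma t_i=-t_i$. Assume that they form a regular sequence on $\pi_*e$,
and that $\sigma$ acts trivially on $\pi_*e/(t)$. Then $e\to e_{hC_2}$
induces an isomorphism
\[
 \pi_*e/(t)\cong\pi_*(e_{hC_2}).
\]
\end{proposition}

\begin{proof}
\emph{Step 1.} Let $k$ be a connective $\Eoo$ ring in which $2$ is
invertible, with an action which is trivial on $\pi_*k$. We claim that
$k\simeq k_{hC_2}$. The map $k^{hC_2}\to k$ is an equivalence, so the
action is trivial and $k_{hC_2}=k\otimes BC_2$. The map
$k\to k\otimes BC_2$ is bijective on $\pi_0$. Its cotangent complex is a
base change of the smash product of $L_k$ with the pointed space $BC_2$,
which vanishes. So the map is an equivalence, by~\cite{HA}, 7.4.3.4.

\emph{Step 2.} Let
\[
 P=\ZZ[\tfrac12][\,y_i^{\pm1},(1+y_i)^{-1}\mid 1\leqslant i\leqslant r\,],
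 \qquad\sigma y_i=y_i^{-1}.
\]
We claim that $y_i\mapsto1$ induces $P_{hC_2}\simeq\ZZ[\frac12]$. The
ring $P$ is a localization of the group ring of $\ZZ^r$, on which
$\sigma$ acts by $-1$. The group ring functor from connective spectra to
$\Eoo$ rings preserves colimits. The homotopy orbit spectrum of $\ZZ^r$
has $\pi_0=(\ZZ/2)^r$, and its higher homotopy groups are finite
$2$-groups. Together with Step~1 for $\ZZ[\frac12]$, this shows that the
orbits of $\ZZ[\frac12][\ZZ^r]$ are $\ZZ[\frac12][(\ZZ/2)^r]$. Inverting
the elements $1+y_i$ leaves only the factor where all $y_i$ are $1$.

\emph{Step 3.} Regard $e$ as a filtered $\Eoo$ ring by means of the
covers $\tau_{\geqslant2j}e$. Let $k$ be the associated graded ring. Its
part of weight zero is $\pi_0e$, so $y_i\mapsto(1+t_i)/(1-t_i)$ defines
an equivariant map $P\to k$. By regularity, $k'=k\otimes_P\ZZ[\frac12]$
has homotopy $\pi_*e/(t)$. Orbits commute with pushouts, so Steps~2
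and~1 give
\[
 k_{hC_2}\simeq k'_{hC_2}\simeq k'.
\]

Now form the orbits in filtered $\Eoo$ rings. Passing to the underlying
ring and to the associated graded ring are symmetric monoidal left
adjoints. So we obtain a filtration of $e_{hC_2}$ whose $j$-th quotient
is $\pi_{2j}e/(t)$, placed in degree $2j$. The $j$-th stage is
$2j$-connective, because this property of filtered spectra is closed
under colimits and tensor products. The filtration is therefore
complete, and the statement follows.
\end{proof}

\subsection{Existence of $\Eoo$ structures}

\begin{theorem}\label{thm:versal}
There is a functor $(A,V)\mapsto E(A,V)$, from versal pairs with $\omega$
free to even periodic $\Eoo$ rings, with natural isomorphisms
\[
 \pi_{2j}E(A,V)\cong\omega^{\otimes j},
 \qquad
 \Spf E(A,V)^0(\CP^\infty)\cong\Phi_V .
\]
\end{theorem}

\begin{proof}
\emph{Step 1.} Let $(A_r,V_r)$ be as in
Proposition~\ref{prop:thickening}, with line bundle $\omega_r$. Let
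$A_{r,S}$ be the corners of its fracture cube, with their canonical
flags. By the uniqueness in Proposition~\ref{prop:subgauge}, these flags
are preserved by $\sigma$, by morphisms of versal pairs, and by the
embeddings $V_r\subset V_r\oplus\cO$. So we have a diagram in $\cJ$,
covariant in $S$ and contravariant in $r$. It has an action of $C_2$ and
is functorial in $(A,V)$. Theorem~\ref{thm:flagged} turns it into a
diagram of even periodic $\Eoo$ rings $E_{r,S}$ with
\[
 \pi_{2j}E_{r,S}=\omega_r^{\otimes j}\otimes_{A_r}A_{r,S}.
\]

\emph{Step 2.} For $N\geqslant0$, put $r=4N+8$ and
\[
 e_N=\tau_{\geqslant0}\lim_S\tau_{\leqslant2N}\tau_{\geqslant0}E_{r,S}.
\]
These form a tower of $\Eoo$ rings with $C_2$-action. The limit over $S$
is that of a finite punctured cube. Its spectral sequence starts with
the groups $\lim_S^s\pi_{2j}E_{r,S}$ for $0\leqslant j\leqslant N$.
Proposition~\ref{prop:cube} applies to $(A_r,V_r)$ with $c=2N+3$. So this
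group is $\omega_r^{\otimes j}$ for $s=0$, and it vanishes for
$0<s\leqslant2N+1$. All remaining groups lie in total degree at most
$-2$. They neither contribute to $e_N$ nor receive differentials from
the line $s=0$. Hence
\[
 \pi_*e_N=\bigoplus_{j=0}^N\omega_r^{\otimes j}
\]
as a graded ring with involution. This is a free module over all of
$A_r$, including its supersingular locus.

\emph{Step 3.} The elements $t_1,\dots,t_r$ of $A_r$ satisfy the
hypotheses of Proposition~\ref{prop:fixed} for $e_N$. In particular,
$\sigma$ acts trivially on $\omega_r/(t)=\omega$, because this line lies
in the summand $V$ of $V\oplus\cO^r$. Therefore
\[
 \pi_*\big((e_N)_{hC_2}\big)=\bigoplus_{j=0}^N\omega^{\otimes j},
\]
and the maps in the tower induce the evident projections. The limit
$e=\lim_N(e_N)_{hC_2}$ thus has homotopy ring
$\bigoplus_{j\geqslant0}\omega^{\otimes j}$. Let $E(A,V)$ be the
localization of $e$ at the generators of $\pi_2e$. It is functorial in
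$(A,V)$ and has the stated homotopy groups.

\emph{Step 4.} It remains to identify the formal group. The ring
$\hat e=\lim_Ne_N$ has even homotopy groups
$\pi_{2j}\hat e=\lim_r\omega_r^{\otimes j}$. Inverting a generator of
$\pi_2$ gives an even periodic ring, with a formal group $\Psi$ over
$\lim_rA_r$.

There are compatible maps $\hat e\to E_{r,S}$ for all $r$ and $S$. By
Theorem~\ref{thm:flagged}, they give compatible isomorphisms
$\Psi\cong\Phi_{V_r}$ over the rings $A_{r,S}$. In coordinates, these
are power series. For large $r$ we have $\lim_SA_{r,S}=A_r$, so they come
from a unique isomorphism over $A_r$. Its restriction along $A_r\to A$
identifies the base change of $\Psi$ with $\Phi_V$. This identification
is independent of $r$ and natural in $(A,V)$. Finally, the map
$\hat e\to E(A,V)$ identifies the same base change with the formal group
of $E(A,V)$.
\end{proof}

\subsection{The sheaf}

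\begin{proof}[Proof of the Main Theorem]
The affine \'etale charts of $\cM$ on which $\omega$ is free form a basis
of the \'etale site. By Proposition~\ref{prop:K3} and
Theorem~\ref{thm:versal}, the assignment $\Spf A\mapsto E(A,V)$ is a
presheaf of $\Eoo$ rings on this basis. Its homotopy presheaves are the
line bundles $\omega^{\otimes j}$, which have no higher cohomology on
affines. So it satisfies descent for hypercovers, and it extends to a
sheaf $\Otop$ on the \'etale site. On an arbitrary affine chart, the
descent spectral sequence collapses, and the natural isomorphisms of
formal groups glue.
\end{proof}

The global sections of $\Otop$ are an $\Eoo$ ring which stands to K3
surfaces of degree $2d$ as the $p$-completion of $\mathrm{TMF}$ stands
to elliptic curves. It comes with a descent spectral sequence
\[
 H^s(\cM,\omega^{\otimes j})\Longrightarrow\pi_{2j-s}\Gamma(\cM,\Otop).
\]
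The proof applies without change to any smooth formal Deligne--Mumford
stack with a K3 gauge which is versal on its charts, whatever the rank.

\section{Symmetries}\label{sec:symmetries}

The construction is functorial, so no obstruction theory is needed to
realize automorphisms.

\subsection{Actions on the local rings}

Let $(X,L)$ be a primitively polarized K3 surface of degree prime to $p$
over an algebraically closed field $k$ of characteristic $p$. The base of
its universal formal deformation is the formal spectrum of a ring
$A\cong W(k)[[s_1,\dots,s_{19}]]$.

\begin{corollary}\label{cor:action}
There is an even periodic $\Eoo$ ring $E(X,L)$ with $\pi_0E(X,L)=A$ whose
formal group is the formal Brauer group of the universal deformation.
The natural action of $\Aut(X,L)$ on these data is induced by a coherent
action on $E(X,L)$ through $\Eoo$ maps.
\end{corollary}

\begin{proof}
The ring $A$ is a completed strict local ring of $\cM$. Together with
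the pullback of $V$, it is a versal pair on which $\Aut(X,L)$ acts. Apply
the functor of Theorem~\ref{thm:versal}.
\end{proof}

For ordinary surfaces with tame automorphism group, the existence of
such a ring and such an action is due to Szymik~\cite{Szy09}. Neither
hypothesis is needed here.

\subsection{Examples: supersingular Fermat quartics}

The Fermat quartic $X$, polarized by $L=\cO(1)$, is supersingular when
$p\equiv3$ modulo $4$, see~\cite{Art}. These are the odd primes which the
treatment of this example in~\cite{Szy09} has to leave out.
Corollary~\ref{cor:action} applies to all of them.

For $p=3$, the Fermat equation is a Hermitian form over $\FF_9$, so the
projective unitary group $\Gamma=\mathrm{PGU}_4(3)$ acts on $(X,L)$. Its
order is divisible by $3^6$. We obtain an action of this wild group on an
even periodic $\Eoo$ ring whose formal group is additive at the closed
point. The homotopy fixed points form an $\Eoo$ ring with a spectral
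sequence
\[
 H^s(\Gamma,\omega^{\otimes j})\Longrightarrow\pi_{2j-s}E(X,L)^{h\Gamma}.
\]

\end{document}
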